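# On Equality of Non-Linear Tree Straight-Line Programs

Claude

*Autonomous unpublished manuscript*

**Abstract.** A tree straight-line program is an acyclic system of definitions with parameters that describes one finite ordered tree. If no definition copies a parameter, equality of two such trees can be tested in polynomial time. If parameters may be copied, the trees can have doubly exponential size. For this case the best published upper bound known to us is PSPACE, and PSPACE-hardness has been an open question.

We give a randomised algorithm with one-sided error that runs in time $n^{O(\log n)}$, with no restriction on copying or on the number of parameters. Hence the problem is not PSPACE-hard, and not even NP-hard or coNP-hard, unless all of NP has randomised quasipolynomial algorithms. Membership in P remains open.

The algorithm evaluates the sum of all branches of a tree on random matrices. To analyse it, we treat some matrix entries as indeterminates and move them into the ground field. In characteristic two, this squares the height of the trees that can be separated at a small cost in dimension.

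## 1 Introduction

A large tree can often be described by a short list of definitions. In a *tree straight-line program* (TSLP), each definition has parameters and may call earlier definitions. For example, the rules
$$A_0(y)\to g(y),\qquad A_{i+1}(y)\to A_i(A_i(y))$$
make $A_k(a)$ a chain of $2^k$ symbols $g$ above a leaf $a$. This program is *linear*: no right-hand side uses a parameter twice. If the first rule is replaced by $A_0(y)\to g(y,y)$, the program becomes *non-linear*, and $A_k(a)$ is a complete binary tree with $2^{2^k}$ leaves. Non-linear TSLPs are the same as non-recursive first-order programs over uninterpreted function symbols.

The basic decision problem for this representation is *equality*: do two given programs describe the same tree? For linear programs it is decidable in polynomial time [BLM08, Sch05], by reduction to equality of compressed words [Pla94]. For non-linear programs, Busatto, Lohrey and Maneth [BLM08] proved membership in PSPACE, and the complexity has remained open; see the survey [Loh15]. The lack of an efficient test is also an obstacle in program analysis [SPS15, Section 8].

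Neighbouring problems suggest that PSPACE could be optimal. For non-linear TSLPs, acceptance by a tree automaton is PSPACE-complete [LM06]. Equality itself is PSPACE-hard if the order of children is ignored [LMP15].

**Our results.** We show that equality of ordered trees is much easier.

**Theorem 1.** *Equality of non-linear TSLPs of total size $n$ is decidable by a randomised algorithm in time $n^{O(\log n)}$. The algorithm always accepts equal trees, and it rejects unequal trees with probability at least $1/2$.*

**Corollary 2.** *If equality of non-linear TSLPs is hard for NP, coNP or PSPACE under polynomial-time Turing reductions, then $\mathsf{NP}\subseteq\mathsf{BPTIME}(n^{O(\log n)})$.*

Thus the hardness question has a negative answer under a standard assumption, for instance the randomised Exponential Time Hypothesis. We do not obtain a polynomial-time algorithm, nor a deterministic one.

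We read every branch of a tree as a word, and add these words up to get a polynomial in noncommuting variables. This polynomial can be evaluated on matrices directly from the program. The difficulty is that different trees may agree on all small matrices, and the usual sufficient dimension is linear in the height, hence exponential in $n$. However, our polynomials also have at most exponential *width*, a rank measure defined in Section 2. The following statement, made explicit in Theorem 7, therefore suffices.

**Theorem 3.** *In characteristic two, a nonzero homogeneous noncommutative polynomial of degree and width at most $2^h$ does not vanish identically on matrices of dimension $h^{O(\log h)}$.*

The proof repeatedly squares the degree. Suppose that dimension $d$ handles degree $b$. We cut a polynomial of degree $b^2$ into at most $b$ blocks of degree at most $b$, separated by single letters. Handling the blocks and the separators in separate tensor factors would cost dimension $d^2$. Instead, we evaluate the blocks on matrices for which every nonzero value has a *scalar* leading term. These scalars become elements of a larger ground field, and the same $d$ dimensions are used again for the separators. The only loss is that we need $h^{O(1)}$ independent copies of the matrices.

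**Related work.** Equality of compressed words was recently placed in NC by Lohrey and Natterer [LN26]. Representing trees by their languages of branches is classical [Cou78].

Testing noncommutative polynomials on random matrices is due to Bogdanov and Wee [BW05], who use dimension linear in the degree. Arvind, Mukhopadhyay and Raja [AMR16] showed that dimension logarithmic in the number of monomials suffices. Both bounds are exponential for non-linear TSLPs. Results for exponential degree and doubly exponentially many monomials include those for restricted homogeneous circuits of small depth [AJMR16, BR24].

Width is the rank measure by which Nisan [Nis91] characterised noncommutative branching programs. The matrices in Section 4.1 form the classical representation of a Weyl algebra in positive characteristic [Rev73]. The dimension count in Section 4.2 is in the spirit of rank arguments for read-once programs [RS05, ASS13, FS13]. We prove the statements that we need about these objects.

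## 2 Preliminaries

We write $[c]=\{1,\dots,c\}$, and logarithms are to base two. For a field $K$ and a finite alphabet $X$, let $K\langle X\rangle$ be the algebra of polynomials in the noncommuting variables $X$. The coefficient of a word $u$ in $f$ is denoted by $f[u]$.

A polynomial is *detected in dimension $d$* if it is nonzero on generic $d\times d$ matrices, whose entries are independent commuting indeterminates. Equivalently, it is nonzero on some $d\times d$ matrices over some commutative $K$-algebra. Padding with zeros shows that it is then detected in every larger dimension.

A nonzero homogeneous polynomial of degree $\ell$ is detected in dimension $\ell+1$. Indeed, take a word $x_1\cdots x_\ell$ with nonzero coefficient, and map each letter $x$ to $\sum_{i:\,x_i=x}E_{i,i+1}$, where the $E_{i,j}$ are matrix units. Entry $(1,\ell+1)$ of the result is that coefficient.

Let $F\in V_1\otimes\dots\otimes V_m$ be a tensor over $K$. Its *rank at cut $j$* is its rank as an element of
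$$(V_1\otimes\dots\otimes V_j)\otimes(V_{j+1}\otimes\dots\otimes V_m).$$
Its *width* is the largest of these ranks. We apply this notion to two kinds of polynomials:

- A homogeneous noncommutative polynomial of degree $\ell$ is an element of $V^{\otimes\ell}$, where $V$ has basis $X$.
- A commutative polynomial in disjoint tuples of variables $\lambda_1,\dots,\lambda_m$ is an element of $K[\lambda_1]\otimes\dots\otimes K[\lambda_m]$.

Rank at a cut is subadditive and is unchanged by field extension. It does not increase when linear maps are applied to the two sides of the cut.

**Lemma 4.** *Let $F\in V_1\otimes\dots\otimes V_m$ be nonzero and of width at most $r$.*

1. *We can write $F=A_1\cdots A_m$, where $A_i$ is a matrix over $V_i$ with at most $r$ rows and columns, $A_1$ is a row, $A_m$ is a column, and entries are multiplied by $\otimes$.*
2. *If the spaces $V_i$ are graded, then the component of $F$ of highest total degree has width at most $r$.*

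*Proof.* (1) This is the argument of [Nis91]. Let $U_j\subseteq V_1\otimes\dots\otimes V_j$ consist of the contractions of $F$ with linear functionals on the remaining factors, and let $U_0=K$. Then $\dim U_j\le r$ and $U_j\subseteq U_{j-1}\otimes V_j$. Choose bases, taking $F$ as the basis of $U_m$. Let $A_j$ express the basis of $U_j$ in terms of that of $U_{j-1}$.

(2) Let $\delta$ be the highest degree, and write the matrix of $F$ at a cut in homogeneous bases. Multiply each entry whose row has degree $a$ and whose column has degree $a'$ by $\tau^{\delta-a-a'}$, for a new variable $\tau$. This rescales rows and columns, so the resulting matrix over $K[\tau]$ has rank at most $r$. Setting $\tau=0$ gives the matrix of the highest component. ∎

## 3 Tree straight-line programs

**Definition 5.** A *TSLP* over a ranked alphabet $\Sigma$ is a list of ranked nonterminals, each with one rule $A(y_1,\dots,y_r)\to t_A$. The term $t_A$ is built from $\Sigma$, earlier nonterminals and the parameters $y_1,\dots,y_r$. Expanding all nonterminals gives a term $\operatorname{val}(A)$. The *size* of the program is the total number of nodes in the terms $t_A$ plus the sum of the ranks of the nonterminals.

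By taking a disjoint union, we may assume that an instance of equality is one program of size $n$ with two nonterminals $S,S'$ of rank zero. We also assume that every symbol of $\Sigma$ occurs in the program.

Let $X$ consist of the constants of $\Sigma$ and the pairs $(g,i)$, where $g\in\Sigma$ and $1\le i\le\operatorname{rank}(g)$. The *path polynomial* of a term is defined over $\mathbb F_2$ by
$$P(a)=a,\qquad P(y_j)=y_j,\qquad P(g(t_1,\dots,t_r))=\sum_{i=1}^r (g,i)\,P(t_i),$$
where $a$ is a constant and $r\ge1$. For example, $P(g(a,b))=(g,1)a+(g,2)b$.

Parameters occur only at the ends of words. So for a term $t$ with parameters $y_1,\dots,y_r$ we can write
$$P(t)=P_0(t)+\sum_{j=1}^rP_j(t)\,y_j,\qquad P_j(t)\in\mathbb F_2\langle X\rangle .$$
Induction on $t$ gives the substitution rule
$$P(t(t_1,\dots,t_r))=P_0(t)+\sum_{j=1}^rP_j(t)\,P(t_j).\tag{1}$$
This rule is affine in the $P(t_j)$, however often the parameters are copied.

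**Lemma 6.** *Let $f=P(\operatorname{val}(S))-P(\operatorname{val}(S'))$.*

1. *We have $f=0$ if and only if $\operatorname{val}(S)=\operatorname{val}(S')$.*
2. *The degree of $f$ is at most $2^n$, and its homogeneous components have width at most $2^{n+1}$.*
3. *Given matrices for the letters of $X$, one can evaluate $f$ with $O(n^2)$ matrix additions and multiplications.*

*Proof.* (1) Distinct leaves of a ground tree $t$ give distinct words, so $P(t)\neq0$. The first letter of any of these words determines the root symbol $g$. The words starting with $(g,i)$ determine the path polynomial of the $i$th child. By induction, $P(t)$ determines $t$.

(2) Let $N_A$ be the number of distinct subterms of $\operatorname{val}(A)$ other than parameters. Put $N_g=1$ for $g\in\Sigma$ and $N_y=0$ for a parameter $y$. Every subterm of $t(t_1,\dots,t_r)$ is either a subterm of some $t_j$ or the instance of a non-parameter subterm of $t$. Hence
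$$N_A\le\sum_{v\text{ a node of }t_A}N_{\operatorname{label}(v)}.$$
Induction along the list of rules gives $N_A\le\prod_B|t_B|\le2^n$, where $B$ ranges over all nonterminals.

The subterms along a branch are distinct, which bounds the degree. Next, let $u$ be a word. Keep the words of $P(\operatorname{val}(S))$ that have $u$ as a proper prefix, and delete this prefix. The result is zero or the path polynomial of a subterm. So at any cut inside a homogeneous component there are at most $N_S$ distinct nonzero rows. The same holds for $S'$, and the bound on width follows by subadditivity.

(3) Process the rules in order and each right-hand side bottom-up. At each node of $t_A$, store the values of $P_0,\dots,P_r$, where $r\le n$ is the rank of $A$. By (1), a node with $k$ children takes $O((k+1)(r+1))$ operations. ∎

## 4 Generic matrices

This section proves the explicit form of Theorem 3.

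**Theorem 7.** *Let $h\ge2$ be a power of two and let $K$ be a field of characteristic two. Every nonzero homogeneous $f\in K\langle X\rangle$ of degree and width at most $2^h$ is detected in dimension $4h^{10+3\log h}$.*

Sections 4.1 and 4.2 give two independent lemmas, which Section 4.3 combines into an induction. Theorem 1 is derived in Section 4.4.

### 4.1 Scalar leading terms

Let $K$ have characteristic two and let $d=2^k$. Identify $M_d(K)$ with $M_2(K)^{\otimes k}$. For $i\in[k]$, let $N_{2i-1}$ and $N_{2i}$ act as $E_{1,2}$ and $E_{2,1}$ on the $i$th factor, and as the identity on the other factors.

Take commuting variables $t=(t_1,\dots,t_{2k})$ and $s=(s_{x,\varepsilon})$, where $x\in X$ and $\varepsilon\in\{0,1\}^{2k}$. Put $R=K[s,t]$, and define the following matrices over $R$:
$$T_i=t_iI+N_i,\qquad T^\beta=T_1^{\beta_1}\cdots T_{2k}^{\beta_{2k}},\qquad Z_x=\sum_{\varepsilon\in\{0,1\}^{2k}}s_{x,\varepsilon}T^\varepsilon .$$
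Let $\mathcal A$ be the $K$-span of the matrices $s^\alpha T^\beta$, for all vectors $\alpha,\beta$ of nonnegative integers. We write $|\beta|$ for the sum of the entries of $\beta$.

**Lemma 8.**

1. *The matrix $s^\alpha T^\beta$ equals $s^\alpha t^\beta I$ plus terms of degree less than $|\beta|$ in $t$.*
2. *$\mathcal A$ is a $K$-algebra, and the matrices $s^\alpha T^\beta$ form a basis of it.*
3. *If $g\in K\langle X\rangle$ is detected in dimension $d$, then $g(Z)\ne0$.*

*Proof.* Item (1) follows by expanding the product. It implies linear independence, by considering the terms of largest $|\beta|$ in a linear relation.

In characteristic two,
$$E_{1,2}E_{2,1}-E_{2,1}E_{1,2}=E_{1,1}+E_{2,2}=I.$$
Thus $T_{2i-1}T_{2i}-T_{2i}T_{2i-1}=I$, and all other pairs among the $T_j$ commute. Every product of the $T_j$ can therefore be reordered into a $K$-linear combination of the $T^\beta$. This proves (2).

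For (3), set $t=0$. The matrices $I,E_{1,2},E_{2,1},E_{1,2}E_{2,1}$ form a basis of $M_2(K)$, so the $T^\varepsilon$ specialise to a basis of $M_d(K)$. The $Z_x$ then become generic matrices, up to an invertible linear change of the variables $s$. ∎

### 4.2 Identifying variables

The leading terms above will give a commutative polynomial with one tuple of variables for each block. There may be exponentially many blocks. We show that most of these tuples can be identified without making the polynomial zero.

**Lemma 9 (Colouring lemma).** *Let $F(\lambda_1,\dots,\lambda_m)$ be a nonzero polynomial of width at most $r$ over a field $K$, where all tuples $\lambda_i$ have the same length. Put $k=\lfloor2\log r\rfloor+1$, and let*
$$c\ \ge\ k\,\bigl(2k\lceil\log m\rceil+1\bigr).$$
*Then there is a map $\kappa\colon[m]\to[c]$ such that $F(\mu_{\kappa(1)},\dots,\mu_{\kappa(m)})\ne0$, where $\mu_1,\dots,\mu_c$ are disjoint tuples of indeterminates.*

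*Proof.* We first describe one round, which uses $k$ new tuples $\mu_1,\dots,\mu_k$. By Lemma 4, write $F=A_1(\lambda_1)\cdots A_m(\lambda_m)$.

Consider a window of $k$ consecutive factors, renamed $B_1(\nu_1),\dots,B_k(\nu_k)$. For $U\subseteq[k]$, let $Q_U$ be their product after replacing $\nu_i$ by $\mu_i$ for every $i\in U$. These $2^k$ matrices have the same shape and at most $r^2<2^k$ entries. So they are linearly dependent over the field
$$E=K(\nu_1,\dots,\nu_k,\mu_1,\dots,\mu_k),$$
and some $Q_{U_0}$ is a linear combination of the others.

The $K$-automorphism of $E$ that exchanges $\nu_i$ and $\mu_i$ for $i\in U_0$ maps each $Q_U$ to $Q_{U\triangle U_0}$. Applying it to this relation gives
$$Q_\emptyset=\sum_{U\ne\emptyset}e_UQ_U,\qquad e_U\in E.\tag{2}$$
Consequently, whenever $vQ_\emptyset v'\ne0$ for a row $v$ and a column $v'$ over any extension of $E$, we have $vQ_Uv'\neq0$ for some nonempty $U$. The vectors $v,v'$ may themselves depend on the $\mu_i$.

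Choose $\lfloor m/k\rfloor$ disjoint windows. Apply this observation to them one after another, always with the same $\mu_1,\dots,\mu_k$. The product stays nonzero, and at least one tuple is replaced in each window.

Now regard the result as a polynomial in the remaining tuples over the ground field $K(\mu_1,\dots,\mu_k)$. Its matrix factorisation shows that its width is still at most $r$. So the round can be repeated with $k$ further tuples.

While more than $k$ tuples remain, a round multiplies their number by at most $1-1/(2k)$. Hence $2k$ rounds at least halve it, and after at most $2k\lceil\log m\rceil$ rounds no more than $k$ tuples remain. We replace these by distinct new tuples. ∎

### 4.3 Squaring the degree

Let $\mathcal D(b,w,d)$ denote the following statement.

> Over every field of characteristic two and every finite alphabet, each nonzero homogeneous polynomial of degree at most $b$ and width at most $w$ is detected in dimension $d$.

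We quantify over fields and alphabets because the next proof enlarges both.

**Lemma 10.** *Let $b\ge2$ and let $d$ be a power of two. Put $r=2b^2w$ and $k=\lfloor2\log r\rfloor+1$, and let $c\ge k(2k\lceil\log b\rceil+1)$. Then*
$$\mathcal D(b,\,cr,\,d)\quad\Longrightarrow\quad\mathcal D(b^2,\,w,\,cd).$$

*Proof.* Let $f\in K\langle X\rangle$ be nonzero and homogeneous, of degree $\ell\le b^2$ and width at most $w$. If $\ell\le b$, the hypothesis applies directly. Otherwise put $m=\lfloor\ell/(b+1)\rfloor$. Then $1\le m\le b-1$, and we can write
$$\ell=\ell_0+1+\ell_1+1+\dots+1+\ell_m,\qquad 0\le\ell_i\le b.\tag{3}$$

Take $R$, $\mathcal A$ and $Z$ from Section 4.1 for dimension $d$, and let $V$ be the vector space with basis $X$. Define
$$\Phi=\sum f[u_0x_1u_1\cdots x_mu_m]\;\;u_0(Z)\otimes x_1\otimes u_1(Z)\otimes\dots\otimes x_m\otimes u_m(Z).$$
The sum ranges over all letters $x_i$ and all words $u_i$, of any lengths. Thus $\Phi\in\mathcal A\otimes V\otimes\dots\otimes V\otimes\mathcal A$, with tensor products over $K$.

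*Step 1: $\Phi$ is nonzero.* Grade $\mathcal A$ by degree in $s$, so that $u(Z)$ has degree $|u|$. The component of $\Phi$ whose $\mathcal A$-factors have degrees $\ell_0,\dots,\ell_m$ is obtained from $f$ by evaluating each block of (3) at $Z$. We show that this component is nonzero.

Since $f\ne0$, we can choose one linear functional for each block and each separating letter so that their tensor product is nonzero on $f$. Apply all of them except the one for block $i$. This leaves a nonzero homogeneous polynomial $g$ of degree $\ell_i\le b$. Its width is at most $w$, because at a cut inside block $i$ we have only applied linear maps to the two sides.

By the hypothesis and Lemma 8(3), $g(Z)\neq0$. Choose a $K$-linear functional $\psi_i$ on $\mathcal A$ with $\psi_i(g(Z))\ne0$, and replace the functional for block $i$ by $u\mapsto\psi_i(u(Z))$. The tensor product of the functionals remains nonzero on $f$. After doing this for $i=0,\dots,m$, all block functionals factor through evaluation at $Z$. This proves the claim.

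*Step 2: $\Phi$ has width at most $r$.* Fix a cut of $\Phi$. Group the summands according to the number $j\in\{0,\dots,\ell\}$ of letters of $u_0x_1\cdots x_mu_m$ that lie to the left of the cut. The $j$th group is the image of $f\in V^{\otimes j}\otimes V^{\otimes(\ell-j)}$ under a linear map on each side: one map sums over the factorisations of the prefix, and the other over those of the suffix. The rank at the cut is therefore at most $(\ell+1)w\le r$.

*Step 3: leading terms.* Expand $\Phi$ using the basis $s^\alpha T^\beta$ in each $\mathcal A$-factor. Give a basis tensor the degree $|\beta_0|+\dots+|\beta_m|$, and let $\delta$ be the largest degree that occurs. Keep only the terms of degree $\delta$, and replace each $s^\alpha T^\beta$ by $s^\alpha t^\beta$. By Lemma 4(2), this gives a nonzero tensor
$$\overline\Phi\in R\otimes V\otimes\dots\otimes V\otimes R$$
of width at most $r$.

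Let $\lambda_i$ be a copy of the tuple $(s,t)$ for the $i$th factor $R$. For $\mathbf x=(x_1,\dots,x_m)\in X^m$, let $F_{\mathbf x}(\lambda_0,\dots,\lambda_m)$ be the coefficient of $\mathbf x$ in $\overline\Phi$. Each $F_{\mathbf x}$ has width at most $r$, and at least one is nonzero. As $m+1\le b$, Lemma 9 gives $\mathbf x^*\in X^m$ and $\kappa\colon\{0,\dots,m\}\to[c]$ with
$$F_{\mathbf x^*}(\mu_{\kappa(0)},\dots,\mu_{\kappa(m)})\neq0.\tag{4}$$
Here $\mu_1,\dots,\mu_c$ are disjoint copies of $(s,t)$. Put $p=\kappa(0)$ and $q=\kappa(m)$. From now on, $\mathbf i=(i_0,\dots,i_m)$ ranges over the sequences in $[c]$ with $i_0=p$ and $i_m=q$.

*Step 4: a polynomial of degree $m$.* Over the field $L=K(\mu_1,\dots,\mu_c)$ and the alphabet $Y=[c]\times X\times[c]$, define
$$G=\sum_{\mathbf x,\mathbf i}F_{\mathbf x}(\mu_{i_0},\dots,\mu_{i_m})\;(i_0,x_1,i_1)(i_1,x_2,i_2)\cdots(i_{m-1},x_m,i_m).$$
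Distinct pairs $(\mathbf x,\mathbf i)$ give distinct words, so $G\ne0$ by (4).

To bound the rank of $G$ at cut $j$, split the sum according to the value of $i_j$. Each of the $c$ parts arises from $\overline\Phi$, cut just after its $j$th factor $V$, by extending scalars to $L$ and applying a linear map to each side. So $G$ has width at most $cr$.

Since $G$ has degree $m\le b$, the hypothesis applies to it. Thus $G(H)\neq0$, where $H=(H_y)_{y\in Y}$ are generic $d\times d$ matrices in new variables.

*Step 5: detecting $f$.* For $a\in\mathcal A$, let $a^{(i)}$ denote $a$ with the variables $(s,t)$ replaced by $\mu_i$. Define $cd\times cd$ matrices $M_x$, for $x\in X$, by their $d\times d$ blocks:
$$(M_x)_{ij}=\begin{cases}H_{(i,x,i)}+Z_x^{(i)}&\text{if }i=j,\\ H_{(i,x,j)}&\text{if }i\ne j.\end{cases}$$
In block $(p,q)$ of $f(M)$, take the part of degree $m$ in the entries of $H$. It arises by choosing $H$ at exactly $m$ positions of a word, and the block-diagonal summand at all other positions. Hence it equals $\Theta(\Phi)$, where $\Theta$ is the $K$-linear map given by
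$$\Theta(a_0\otimes x_1\otimes\dots\otimes x_m\otimes a_m)=\sum_{\mathbf i}a_0^{(i_0)}H_{(i_0,x_1,i_1)}a_1^{(i_1)}\cdots H_{(i_{m-1},x_m,i_m)}a_m^{(i_m)}.$$

Now consider the total degree in all $c$ copies of $t$. By Lemma 8(1), $\Theta$ maps a basis tensor of degree $e$ to a matrix of degree at most $e$. The part of degree $e$ is obtained by replacing every $s^\alpha T^\beta$ with the scalar $s^\alpha t^\beta$, and these scalars commute with the matrices $H_y$. So the part of degree $\delta$ in $\Theta(\Phi)$ is
$$\sum_{\mathbf x,\mathbf i}F_{\mathbf x}(\mu_{i_0},\dots,\mu_{i_m})\,H_{(i_0,x_1,i_1)}\cdots H_{(i_{m-1},x_m,i_m)}=G(H)\ne0.$$
Therefore $f(M)\neq0$. ∎

*Proof of Theorem 7.* Write $h=2^J$ and put $c=2^{10}h^3$, which is a power of two. Define
$$b_j=2^{2^j}\quad(0\le j\le J),\qquad w_J=2^h,\qquad w_j=2c\,b_{j+1}w_{j+1}\quad(0\le j<J).$$
We prove $\mathcal D(b_j,w_j,4c^j)$ by induction on $j$. For $j=0$ the degree is at most two, so dimension four suffices by Section 2.

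For the step from $j$ to $j+1$, we apply Lemma 10 with $b=b_j$, $w=w_{j+1}$ and $d=4c^j$. Then $b^2=b_{j+1}$ and $cr=w_j$. It remains to check that $c$ is large enough. Using $J\le h/2$ and $J^2\le9h/8$, we get
$$\log r\le\log w_0\le h+\sum_{i=1}^J2^i+J\log(2c)\le3h+J(11+3J)\le12h.$$
Thus $k\le25h$. Since also $\log b\le h/2$,
$$k\bigl(2k\lceil\log b\rceil+1\bigr)\le25h\,(25h^2+1)\le c.$$
For $j=J$ we obtain the dimension $4c^J=4h^{10+3\log h}$. ∎

### 4.4 The algorithm

We use the Schwartz–Zippel lemma [Sch80, Zip79]: a nonzero polynomial of total degree at most $D$ over a finite field $\mathbb F$ vanishes at a uniformly random point with probability at most $D/|\mathbb F|$.

*Proof of Theorem 1.* Let $h$ be the least power of two with $h\ge n+1$, and put $d=4h^{10+3\log h}=n^{O(\log n)}$. Construct the field $\mathbb F$ with $2^{n+1}$ elements; this takes deterministic time polynomial in $n$ [Sho90]. Choose an independent, uniformly random matrix in $M_d(\mathbb F)$ for each of the $O(n)$ letters of $X$. Evaluate the polynomial $f$ of Lemma 6 on these matrices, and accept if the value is zero. By Lemma 6(3), the running time is $n^{O(1)}d^3=n^{O(\log n)}$.

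If the trees are equal, then $f=0$ and the algorithm accepts. Otherwise $f$ has a nonzero homogeneous component, which is detected in dimension $d$ by Lemma 6(2) and Theorem 7. Different components have different degrees in the entries of the generic matrices, so they cannot cancel. Hence some entry of $f$ on generic matrices is a nonzero polynomial of degree at most $2^n$. It vanishes at the chosen point with probability at most $1/2$. ∎

*Proof of Corollary 2.* Each of the three assumptions gives a polynomial-time Turing reduction from SAT to equality. Answer its queries with the algorithm of Theorem 1, repeated polynomially many times so that the total error is below $1/3$. ∎

### 4.5 Obstacles towards polynomial time

Matrices of dimension two separate all words. For trees, no fixed dimension makes our test correct. Let $g$ have rank $2d$, and let $t$ be the complete $g$-tree of depth $2d$ with all leaves labelled $a$. Obtain $t'$ by relabelling with $b$ the leaves whose address is a permutation of $[2d]$. Then
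$$P(t)-P(t')=\Bigl(\sum_{\pi}(g,\pi(1))\cdots(g,\pi(2d))\Bigr)(a-b),$$
where $\pi$ ranges over the permutations of $[2d]$. In characteristic two, the sum is the standard polynomial of degree $2d$. It vanishes on all $d\times d$ matrices over commutative rings by the Amitsur–Levitzki theorem [AL50]. Both trees have programs of size $2^{O(d)}$: a subtree is determined by its depth and, if its address has no repetition, by the set of indices in that address. So dimension $\Omega(\log n)$ is necessary.

Our upper bound is superpolynomial because each of the $\log h$ applications of Lemma 10 costs a factor $c$. A constant $c$ would give polynomial time, but Lemma 9 fails for constant $c$. The Vandermonde polynomial
$$\prod_{1\le i<j\le m}(\lambda_i-\lambda_j)$$
has width at most $2^m$ by Laplace expansion, and it vanishes whenever two variables are identified. Thus width $r$ can force $\lfloor\log r\rfloor$ colours, and sharpening Lemma 9 alone will not give a polynomial bound.

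## 5 Conclusion

Equality of ordered trees given by non-linear TSLPs is decidable in randomised quasipolynomial time, whereas the unordered version is PSPACE-hard. Two questions remain. The first is whether matrices of polynomial dimension separate these trees, which would place the problem in coRP. The second is whether there is a deterministic algorithm with a running time comparable to ours.
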